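\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{construction}[equation]{Lemma/Construction}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{fact}[equation]{Fact}
\newtheorem*{notation}{Notation}
\newcommand{\fk}{\mathfrak}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Or}{\mathbb S}
\newcommand{\la}[1]{\lambda_{\mathfrak{#1}}}
\newcommand{\addN}{\operatorname{add}(\mathcal N)}
\newcommand{\covN}{\operatorname{cov}(\mathcal N)}
\newcommand{\nonN}{\operatorname{non}(\mathcal N)}
\newcommand{\cofN}{\operatorname{cof}(\mathcal N)}
\newcommand{\covM}{\operatorname{cov}(\mathcal M)}
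\newcommand{\nonM}{\operatorname{non}(\mathcal M)}
\newcommand{\LCU}{\mathsf{LCU}}
\newcommand{\COB}{\mathsf{COB}}

\title[Cicho\'n's maximum with $\mathfrak a$ and $\mathfrak u$]{Cicho\'n's maximum with the almost disjointness and ultrafilter numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E17, 03E35}
\keywords{Cicho\'n's diagram, reaping number, ultrafilter number, mad families, forcing}

\begin{document}

\begin{abstract}
Relative to ZFC, we prove the consistency of
\begin{multline*}
\aleph_1<\fk p<\fk h<\fk s<\addN<\covN<\fk b<\nonM<\\
<\covM<\fk d<\nonN<\cofN<\fk r<\fk u<2^{\aleph_0}.
\end{multline*}
In particular, $\aleph_1<\fk r<\fk u<2^{\aleph_0}$ is consistent. From one measurable cardinal we get in addition
\[\nonM<\fk a<\covM,\]
and thus sixteen different values.
\end{abstract}

\maketitle

\section*{Introduction}

The background needed for this paper is ccc forcing, in the language of complete Boolean algebras, and the classical cardinal characteristics as presented in \cite{BJ,Bl10}. Besides the entries of Cicho\'n's diagram, we consider those of Figure~\ref{fig}, where arrows stand for inequalities provable in ZFC.

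\begin{figure}[ht]
\[
\xymatrix@=3ex{
&&&\fk s\ar[r]&\fk d\ar[r]&\fk i\\
\aleph_1\ar[r]&\fk p\ar[r]&\fk h\ar[r]\ar[ur]&\fk b\ar[r]\ar[ur]\ar[dr]&\fk r\ar[r]\ar[ur]&\fk u\\
&&&&\fk a
}
\]
\caption{\label{fig}The combinatorial characteristics.}
\end{figure}

How many of these cardinals can be different in one model? Ten values in Cicho\'n's diagram were obtained from strongly compact cardinals by Goldstern, Kellner and Shelah \cite{GKS}, and in a second order by Kellner, Shelah and T\u{a}nasie \cite{KST}. Goldstern, Kellner, Mej\'ia and Shelah removed the large cardinals \cite{GKMS22}. They then added $\fk m,\fk p,\fk h$ \cite{GKMS21a} and $\fk s,\fk r$ \cite{GKMS21b}, which gave fifteen values. Yamazoe \cite{Ya} added the evasion number to Cicho\'n's maximum.

These methods do not separate $\fk u$ or $\fk a$ from the rest. The members of an ultrafilter base, or of a mad family, have to be related to one another, so these two numbers are not given as bounding or dominating numbers of a Borel relation. In this paper we add both (Theorem~\ref{thm:main}).

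\medskip
\textbf{Regarding the ultrafilter number,} even $\fk r<\fk u$ on its own is an obstacle. ZFC proves $\fk r\ge\min(\fk d,\fk u)$ \cite{Au}. Goldstern and Shelah \cite{GS} forced $\aleph_1=\fk r<\fk u=\aleph_2$ by a countable support iteration; see also \cite{Sh92}. As far as we know, all earlier models of $\fk r<\fk u$ satisfy $2^{\aleph_0}=\aleph_2$.

Our forcing is the union of a two-dimensional system of subalgebras, indexed by ``boxes''. In each box we diagonalize ultrafilters, which keeps $\fk r$ small. To keep $\fk u$ large, we must prevent such local decisions from being assembled into one filter. So we link some pairs of Cohen reals, lying in incomparable boxes, by making them eventually equal or eventually opposite. The links are chosen by a preliminary generic sequence, the ``oracle'', and neither of the two boxes knows about a link between them. A small ultrafilter base would have to decide too many Cohen reals without this information, and would violate some link.

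\medskip
\textbf{Regarding the almost disjointness number,} we use Shelah's observation \cite{Sh04} that an ultrapower of a ccc forcing by a measure on $\kappa$ destroys all mad families of size at least $\kappa$. We take an ultrapower at every second step.

\medskip
\textbf{Regarding Cicho\'n's diagram,} the difficulty is, as in \cite{GMS,KST}, to keep $\fk b$ small while adding partial eventually different reals. Here these reals also have to be generic for all boxes at once, and the argument has to pass through ultrapowers. We achieve this by carrying along a small family of Boolean retractions onto each box.

Several ingredients are adapted from earlier work. Guardrails, and the idea of closing the domain of a partial forcing under a few limit operations, come from \cite{GMS,GKS}. The use of automorphisms to preserve splitting families follows \cite{JS,GKMS21b}. The final restriction to elementary submodels is the method of \cite{GKMS22}, and $\fk p$ and $\fk h$ are treated as in \cite{GKMS21a}. We do not separate $\fk m$, $\fk e$, $\fk g$ or $\fk i$ from the other values; see Remark~\ref{rem:end}.

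\section{Partial forcings, retractions and ultrapowers}

\begin{notation}
An \emph{algebra} is a complete ccc Boolean algebra, and $\A\lessdot\B$ means that $\A$ is a complete subalgebra of $\B$. By the ccc, a subalgebra is complete as soon as it is closed under countable joins. A name for a real is identified with the countable family of Boolean values describing it; it is an $\A$-name if these lie in $\A$. A set of names for subsets of $\omega$ is \emph{centered} if all its finite intersections are forced to be infinite.
\end{notation}

\subsection{Five relations and their partial forcings}

We use the following relations. Their bounding and dominating numbers $(\fk b_\ell,\fk d_\ell)$ are listed on the right; see \cite{BJ,Bl10}.
\[
\begin{array}{lll}
f\,R_0\,g:& f\in2^\omega\text{ is eventually constant on }g\in[\omega]^\omega&(\fk s,\fk r)\\
f\,R_1\,g:& (\forall^*n)\,f(n)\in g(n),\text{ where }|g(n)|\le n\text{ for all }n&(\addN,\cofN)\\
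f\,R_2\,g:& \text{the Borel null set }f\text{ does not contain }g&(\covN,\nonN)\\
f\,R_3\,g:& (\forall^*n)\,f(n)\le g(n)&(\fk b,\fk d)\\
f\,R_4\,g:& (\forall^*n)\,f(n)\ne g(n)&(\nonM,\covM)
\end{array}
\]
If $f\,R_\ell\,g$, we say that $g$ \emph{bounds} $f$; for $\ell=0$ we also say that $g$ \emph{decides} $f$. The following are variants of the two properties used in \cite{GKS,KST}.

\begin{definition}\label{def:lcu}
Let $\theta,\theta_1,\dots,\theta_n$ be regular uncountable cardinals.
\begin{itemize}
\item $\LCU_\ell(\theta)$: there is a sequence $(f_\alpha)_{\alpha<\theta}$ such that each $g$ bounds only boundedly many $f_\alpha$.
\item $\COB_\ell(\theta_1,\dots,\theta_n)$: there are $g_e$ for $e\in\theta_1\times\dots\times\theta_n$ such that each $f$ is bounded by $g_e$ whenever all entries of $e$ are large enough.
\end{itemize}
\end{definition}

The first property implies $\fk b_\ell\le\theta\le\fk d_\ell$. The second implies $\fk b_\ell\ge\min_i\theta_i$ and $\fk d_\ell\le\max_i\theta_i$.

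\begin{definition}
Let $\C\lessdot\B$. The \emph{partial forcings with memory $\C$} are the following posets in the $\B$-extension.
\begin{itemize}
\item Type 0: the Mathias forcing $\mathbb M(F)$, for a centered set $F$ of $\C$-names.
\item Types 1, 2, 3, 4: localization, random, Hechler and eventually different forcing, respectively, as computed in the $\C$-extension.
\end{itemize}
Except in type 2, a condition is a pair $(s,E)$ of a finite sequence $s$, the \emph{trunk}, and a finite set $E$ of reals. Stronger conditions extend $s$ and $E$. In type 0 we have $E\subseteq F$, and new 1's may be put into $s\in2^{<\omega}$ only at places in $\bigcap E$. In types 1, 3 and 4, a new value $s(n)$ has to contain, dominate or avoid, respectively, all $f(n)$ with $f\in E$. In type 1 we require $|s(n)|\le n$ and $|E|\le|s|$.

An \emph{explicit condition} consists of a trunk $s$ and a finite set $E$ of $\C$-names, with $2|E|\le|s|$ in type 1. In type 2, it consists of a trunk $s\in2^{<\omega}$ and a $\C$-name for a closed subset of $[s]$ of relative measure greater than $\frac12$.
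\end{definition}

The generic real of type $\ell\ge1$ is an $R_\ell$-bound for the $\C$-extension. The same holds for $\ell=0$ if $F$ consists of all names forced to lie in a given nonprincipal ultrafilter of that extension. The generic of any $\mathbb M(F)$ is almost contained in each member of $F$.

Consider three properties of an indexed family of conditions.
\begin{itemize}
\item[$(*_0)$] Any two members are compatible.
\item[$(*_1)$] For every $n$ there is $n'$ such that among any $n'$ members, some $n$ have a common extension.
\item[$(*_2)$] Any finitely many members have a common extension.
\end{itemize}

\begin{fact}\label{fact:trunk}
If $m\le2$ and $\ell>m$, then a family of explicit conditions of type $\ell$ with a common trunk is forced to satisfy $(*_m)$. In $(*_1)$ one can take $n'=2n$.
\end{fact}

Given partial forcings $Q_\gamma$, we write $\B[Q_\gamma:\gamma\in\Gamma]$ for the completion of $\B$ followed by their finite support product. This is ccc, as all $Q_\gamma$ are $\sigma$-linked. A dense subset is formed by the pairs $(p,\bar q)$, where $p\in\B\setminus\{0\}$ and $\bar q$ assigns explicit conditions to finitely many coordinates. We call these pairs \emph{explicit} as well. A \emph{guardrail} assigns an explicit condition to every coordinate.

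\subsection{Retractions}

For $\A\lessdot\B$, a \emph{retraction} is a Boolean homomorphism $\rho:\B\to\A$ that is the identity on $\A$. It need not preserve infinite joins. Note that every nonzero $a\le\rho(p)$ in $\A$ is compatible with $p$, as $\rho(a\wedge p)=a$.

\begin{lemma}\label{lem:sik}
Let $\A\lessdot\B$ and $(a_i,b_i)\in\A\times\B$ for $i\in I$. Assume that for each finite $I'\subseteq I$, every nonzero element of $\A$ below $\bigwedge_{I'}a_i$ is compatible with $\bigwedge_{I'}b_i$. Then there is a retraction $\rho$ with $\rho(b_i)\ge a_i$ for all $i$.
\end{lemma}

\begin{proof}
Let $K$ be the ideal generated by the elements $a_i\wedge\neg b_i$. Suppose that a nonzero $a\in\A$ is covered by finitely many of them. Shrinking $a$, we can assume that it decides the corresponding $a_i$; this contradicts the assumption. So $\A$ embeds into $\B/K$. As $\A$ is complete, Sikorski's extension theorem extends the inverse of this embedding to a homomorphism $\B/K\to\A$.
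\end{proof}

\begin{lemma}\label{lem:step}
Let $\A\lessdot\B$, let $Q_\gamma$ $(\gamma\in\Gamma)$ be partial forcings with memories $\C_\gamma\lessdot\B$, and let $\Gamma'\subseteq\Gamma$. Assume that for each $\gamma\in\Gamma'$ one of the following holds:
\begin{enumerate}
\item[(i)] $\C_\gamma\subseteq\A$ and $Q'_\gamma=Q_\gamma$;
\item[(ii)] $Q_\gamma$ has type 4, and $Q'_\gamma$ is the type 4 forcing with memory $\C_\gamma\cap\A$.
\end{enumerate}
Let $\mathcal R$ be a set of retractions from $\B$ to $\A$ that map $\C_\gamma$ into itself in case (ii). Assume that for each $p>0$ there is $\rho\in\mathcal R$ with $\rho(p)>0$. Then:
\begin{enumerate}
\item[(a)] $\A^+=\A[Q'_\gamma:\gamma\in\Gamma']$ is, canonically, a complete subalgebra of $\B^+=\B[Q_\gamma:\gamma\in\Gamma]$.
\item[(b)] For each guardrail $h$, every $\rho\in\mathcal R$ extends to a retraction $\rho^h:\B^+\to\A^+$ such that $\rho^h(p,\bar q)>0$ whenever $\rho(p)>0$ and $\bar q\subseteq h$.
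\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\rho\in\mathcal R$. For a name $f$ of an element of $\omega^\omega$, the values $\rho\|f(n)=l\|$, $l\in\omega$, are pairwise disjoint. Let $\rho f$ be the name whose $n$-th entry is $l$ on $\rho\|f(n)=l\|$, and is $0$ outside the join of these values. Then
\begin{equation}\label{eq:rho}
\|\rho f(n)\ne l\|\le\rho\|f(n)\ne l\|.
\end{equation}
Define $\rho\bar q$ from $\bar q$ by deleting the coordinates outside $\Gamma'$, keeping those of case (i), and replacing each name $f$ by $\rho f$ in case (ii). We claim:
\begin{equation}\label{eq:red}
\text{every explicit }(p',\bar q')\le(\rho(p),\rho\bar q)\text{ in }\A^+\text{ is compatible with }(p,\bar q).
\end{equation}
Let $e$ be the meet of the finitely many values $\|f(n)\ne s'(n)\|$, where $\gamma$ is a coordinate of case (ii), $\bar q(\gamma)=(s,E)$, $\bar q'(\gamma)=(s',E')$, $f\in E$ and $|s|\le n<|s'|$. By \eqref{eq:rho} we have $p'\le\rho(e)$. Hence $\rho(p\wedge e\wedge p')=p'>0$. So $p\wedge e\wedge p'$ is nonzero, and it forces that $\bar q$ and $\bar q'$ are compatible at every coordinate.

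The inclusion of the explicit conditions of $\A^+$ into $\B^+$ preserves order and incompatibility. By \eqref{eq:red}, each $(p,\bar q)$ has a reduction. This proves (a).

For (b), apply Lemma~\ref{lem:sik} to all pairs $\big((\rho(p),\rho\bar q),(p,\bar q)\big)$ with $\bar q\subseteq h$. These are closed under finite meets, so \eqref{eq:red} gives the hypothesis. The resulting retraction satisfies $\rho^h(p)\ge\rho(p)$ and $\rho^h(\neg p)\ge\rho(\neg p)$ for all $p\in\B$, so it extends $\rho$.
\end{proof}

The Hewitt--Marczewski--Pondiczery theorem on the density of products yields:

\begin{fact}\label{fact:guard}
If $|\Gamma|\le2^\mu$ and each $Q_\gamma$ has at most $\mu$ explicit conditions, then there is a set of at most $\mu$ guardrails such that every finite $\bar q$ is contained in one of them.
\end{fact}

\subsection{Ultrapowers}

Let $\mathcal U$ be a nonprincipal $\kappa$-complete ultrafilter on a measurable cardinal $\kappa$. The following is a consequence of \L o\'s's theorem for $L_{\kappa,\kappa}$; cf.\ \cite{Sh04}.

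\begin{fact}\label{fact:ult}
If $\B$ is an algebra, then so is $\B^\kappa/\mathcal U$, and countable joins in it are computed coordinatewise. Therefore:
\begin{enumerate}
\item[(a)] $\B\lessdot\B^\kappa/\mathcal U$ via the constant functions, and $\A\lessdot\B$ implies $\A^\kappa/\mathcal U\lessdot\B^\kappa/\mathcal U$.
\item[(b)] The names for reals in the ultrapower are the classes $[x_\beta]$ of sequences $(x_\beta)_{\beta<\kappa}$ of $\B$-names. For a Borel property $\varphi$ we have $\|\varphi([x_\beta])\|=[\,\|\varphi(x_\beta)\|\,]$.
\end{enumerate}
\end{fact}

\section{The initial forcing}\label{sec:init}

\subsection{Boxes, links and the oracle}

\begin{assumption}\label{asm}
In the ground model $V$,
\begin{multline*}
\aleph_1<\la p<\kappa<\la h<\la s<\lambda_1<\lambda_2<\lambda_3<\lambda_4<\la a<\\
<\lambda_5<\lambda_6<\lambda_7<\lambda_8<\la r<\la u<\lambda_9
\end{multline*}
are regular, and $\kappa$ is measurable, as witnessed by $\mathcal U$. We set $\mu=\lambda_9^+$ and $\lambda=\mu^{++}$. GCH holds below $\mu$, and $2^\mu=\lambda$.
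\end{assumption}

\begin{definition}
Set $\Delta=\lambda_3\times\lambda_6$.
\begin{itemize}
\item A \emph{box} is a set $\xi\times\eta$ with $0<\xi<\lambda_3$ and $0<\eta<\lambda_6$.
\item A \emph{link} is a triple $(\xi,\eta,\varepsilon)$ with $(\xi,\eta)\in\Delta$, $\xi,\eta>0$ and $\varepsilon\in2$.
\item $\Or$ consists of the sequences of length less than $\la u$ whose entries are links or the symbol $*$, ordered by end-extension. The \emph{oracle} $\sigma$ is the $\Or$-generic sequence over $V$.
\item For $Z\subseteq\Delta$, we get $s^Z$ from $s$ by replacing each link with $(\xi,\eta)\notin Z$ by $*$. We set $V_Z=V[\sigma^Z]$.
\end{itemize}
\end{definition}

$\Or$ has size $\la u$ and is ${<}\la u$-closed, so Assumption~\ref{asm} remains true in $V[\sigma]$. Each $V_Z$ is closed under ${<}\la u$-sequences in $V[\sigma]$. The map $s\mapsto s^Z$ is a projection onto its range $\Or^Z$. So $V[\sigma]$ is a generic extension of $V_Z$ by $\{s\in\Or:s^Z\subseteq\sigma^Z\}$.

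\begin{lemma}\label{lem:oracle}
\begin{enumerate}
\item[(a)] There are unboundedly many $i<\la u$ with $\sigma(i)=*$.
\item[(b)] Let $(\xi,\eta,\varepsilon)$ be a link with $(\xi,\eta)\notin Z$. If $X\in V_Z$ is unbounded in $\la u$ and $\sigma^Z(i)=*$ for all $i\in X$, then $\sigma(i)=(\xi,\eta,\varepsilon)$ for some $i\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) holds by density. For (b), let $s\in\Or$ be such that $s^Z$ forces $\dot X$ to be as described. Find $u\supseteq s^Z$ in $\Or^Z$ and $i$ with $|s|\le i<|u|$ such that $u\Vdash i\in\dot X$. Then $u(i)=*$. Modify $u$ by writing $s$ on the first $|s|$ places and the given link at place $i$. The result $s'$ extends $s$ and satisfies $(s')^Z=u$.
\end{proof}

\begin{definition}
The countable forcing $\mathbb L_\varepsilon$ consists of all pairs $(s,s')$ from $2^{<\omega}$, and of all triples $(s,s',m)$ such that $m\le|s|=|s'|$ and $s(n)+s'(n)\equiv\varepsilon\pmod 2$ for $m\le n<|s|$. A stronger condition extends $s$ and $s'$, and keeps $m$ if $m$ is present.
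\end{definition}

The triples are dense, so the sum of the two generic reals is eventually $\varepsilon$. Each of the two coordinates is a complete subforcing isomorphic to Cohen forcing. Every condition of the first of these is compatible with every condition of the second.

Finally, we fix a group that will act on the forcing.

\begin{definition}
Let $J_0=\la s\sqcup\la r$, $J_1=\lambda_1\sqcup\lambda_8$ and $J_2=\lambda_2\sqcup\lambda_7$ be formed from disjoint copies of these six cardinals. For $\ell\le4$ set $J^\ell=\bigcup_{\ell\le m\le2}J_m$, and set $J=J^0$. So $J^3=J^4=\emptyset$.

A \emph{segment of $J^\ell$} is a union of proper initial segments, one from each of the cardinals that make up $J^\ell$. For $Y\subseteq J$, let $G(Y)$ be the free abelian group with generators $\pi_{j,k}$ for $j\in Y$ and $k\in\omega$. We set $G=G(J)$.
\end{definition}

\subsection{The construction}

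From now on, $V[\sigma]$ is the ground model for our algebras.

\begin{construction}\label{con}
There are algebras $\B_t$ and $\B^B_t$, for $t\le\la a$ and boxes $B$, with the following properties.
\begin{enumerate}
\item[(a)] $\B^B_t\lessdot\B_t$ and $|\B_t|=\lambda$. The algebras are $\lessdot$-increasing in $t$ and in $B$, and $\B_t=\bigcup_B\B^B_t$.
\item[(b)] $G$ acts on $\B_t$, extending the earlier actions and preserving each $\B^B_t$. Every element is fixed by $G(J\setminus Y)$ for some segment $Y$ of $J$.
\item[(c)] For each box $B$, the system of all $\B^{B_0}_{t'}$ with $B_0\subseteq B$ and $t'\le t$, together with its embeddings and the action of $G$, belongs to $V_B$.
\item[(d)] For each box $B$ there is a set $\mathcal R^B_t$ of at most $\mu$ retractions from $\B_t$ to $\B^B_t$ with the following property. If $p>0$ and $\delta\in\Delta\setminus B$, then for all large enough $k$ there is $\rho\in\mathcal R^B_t$ with
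\[\rho(p)>0\qquad\text{and}\qquad\rho\|c_\delta(k)=n\|=0\text{ for all }n.\]
Here $c_\delta$ is a Cohen real added at stage 0. Each $\rho\in\mathcal R^B_{t'}$, $t'<t$, has a designated extension in $\mathcal R^B_t$, and its designated extensions form a chain.
\end{enumerate}
\end{construction}

In (a), we treat canonical complete embeddings as inclusions.

\begin{proof}
Formally, the recursion takes place in $V$ and defines $\Or$-names, for which (a)--(d) are forced. To ``choose an object in $V_B$'' means to choose an $\Or^B$-name for it. So the whole sequence of such choices is in $V_B$.

We build $\B^B_t$ in $V_B$. Ultrapowers by $\mathcal U$, completions of ccc posets and names for reals are the same in $V_B$ and in $V[\sigma]$, since $V_B$ is closed under $\kappa$-sequences. Any $\kappa$ boxes are contained in a box, and likewise for segments. Thus the last assertions of (a) and (b) only have to be checked on a dense set, and they pass to ultrapowers.

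\smallskip
\textbf{Stage 0.} $\B_0$ is the completion of a finite support product of countable forcings. It adds Cohen reals $c_\nu\in\mathbb Z^\omega$ for $\nu\in\lambda\sqcup\Delta\sqcup J$, and reals $g_{i,\delta}\in2^\omega$ for $i<\la u$ and $\delta\in\Delta$. If $\sigma(i)=(\xi,\eta,\varepsilon)$, then the pair $(g_{i,(\xi,0)},g_{i,(0,\eta)})$ is added by a single factor $\mathbb L_\varepsilon$. Every other $g_{i,\delta}$ has its own Cohen factor.

To get $\B^B_0$, omit $c_\delta$ and $g_{i,\delta}$ for $\delta\in\Delta\setminus B$. If only one real of a linked pair remains, it has a Cohen factor. A box containing $(\xi,0)$ and $(0,\eta)$ also contains $(\xi,\eta)$, so $\B^B_0\in V_B$.

The generator $\pi_{j,k}$ acts by adding 1 to $c_j(n)$ for all $n\ge k$, and does not move the other reals.

For (d), let $p'$ be a condition on those factors that are not entirely in $\B^B_0$, and let $a$ be a reduction of $p'$ that uses only these factors. Let $\delta\notin B$, and let $k$ be at least the length of $p'(\delta)$. Apply Lemma~\ref{lem:sik} to $(a,p')$ and the pairs $(1,\|c_\delta(k)\ne n\|)$, $n\in\mathbb Z$. The resulting retraction works for every condition whose part on these factors is $p'$. There are only $\la u$ many triples $(p',\delta,k)$.

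\smallskip
\textbf{From $t$ to $t+1$, for even $t$.} We describe the memories first, and then the iterands.

In $V$, choose a family $\mathcal N_t$ of $\lambda$ many elementary submodels $N$ of a large $H(\theta)$, with $|N|=\mu\subseteq N$ and $N^\omega\subseteq N$. Each $N$ should contain $\Or$ and the names for everything constructed so far, and the sets $N\cap\lambda$ should be cofinal in $[\lambda]^\mu$. As $\Or\subseteq N$, we have $N[\sigma]\cap\lambda=N\cap\lambda$, and these sets remain cofinal in $V[\sigma]$. Put
\[\C_N=\B_t\cap N[\sigma]\qquad\text{and}\qquad\C^B_N=\B^B_t\cap N[\sigma].\]
These are $G$-invariant subalgebras of size $\mu$. They are closed under countable joins, and hence complete. Moreover:
\begin{itemize}
\item Every subset of $\B_t$ of size at most $\mu$ is contained in some $\C_N$.
\item $\mathcal R^B_t\subseteq N[\sigma]$, so each $\rho\in\mathcal R^B_t$ maps $\C_N$ into $\C^B_N$.
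\item $(\C^B_N)_{N\in\mathcal N_t}$ is in $V_B$, because $\C^B_N$ is the image of $N\cap\lambda$ under an enumeration of $\B^B_t$ that we can choose beforehand in $V_B$.
\end{itemize}
For $\ell\le3$ and a segment $Y$ of $J^\ell$, let
\[\C^\ell(t,N,B,Y)=\{a\in\C^B_N:\ a\text{ is fixed by }G(J^\ell\setminus Y)\}.\]
This is a complete subalgebra. It is $G$-invariant because $G$ is abelian.

Some of the Mathias generics below will be called \emph{selected}. Fix a $\B_t$-name $U_t$ for a nonprincipal ultrafilter on $\omega$ that contains all earlier $U_{t'}$ and all earlier selected generics. We will check below that this is possible.

For $\C=\C^0(t,N,B,Y)$, list the following centered sets of $\C$-names.
\begin{enumerate}
\item[(F1)] The set of all names forced to lie in one nonprincipal ultrafilter of the $\C$-extension, whose name we choose in $V_B$.
\item[(F2)] Every centered set of size less than $\la h$.
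\item[(F3)] For each $s\in\Or$ with $s^B\subseteq\sigma^B$, the set $F_s$ of all $\C$-names $z$ such that $s$ forces, over $V_B$, the statement ``$\Vdash_{\B_t}z\in U_t$''.
\item[(F4)] Only for $B=1\times1$, $Y=\emptyset$ and one fixed $N$: the set $\{\omega\setminus a_{t'}:t'<t\text{ even}\}$. Its generic will be called $a_t$.
\end{enumerate}
This list is in $V_B$. The set $F_s$ is centered because $s$ forces this, and being centered is absolute. The set in (F4) is centered by induction and a density argument.

Now let $\B_{t+1}=\B_t[Q_\gamma:\gamma\in\Gamma]$, with the following coordinates.
\begin{itemize}
\item For each $N\in\mathcal N_t$ there is one coordinate, carrying the type 4 forcing with memory $\C_N$.
\item Let $\ell\le3$, let $N,B,Y$ be as above, and let $Q$ be the type $\ell$ forcing with memory $\C^\ell(t,N,B,Y)$. For $\ell=0$, let $Q$ range over the $\mathbb M(F)$ with $F$ in the list. For each $\tau\in G(Y)$ there is a coordinate carrying the name $\tau Q$. We say that these coordinates \emph{have box $B$}, and we call the one with $\tau=\mathrm{id}$ \emph{principal}.
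\end{itemize}
There are $\lambda$ coordinates, and each has at most $\mu$ explicit conditions.

The selected generics are the principal ones for the sets $F_s$ with $s\subseteq\sigma$. These $F_s$ are forced to be contained in $U_t$. So by density, $U_t$ together with the selected generics is forced to have infinite finite intersections. By induction, the $U_t$ can therefore be chosen as required.

We define $\B^B_{t+1}$ over $\B^B_t$ in the same way, using the coordinates whose box is contained in $B$, and all type 4 coordinates, the latter now with memory $\C^B_N$. This takes place in $V_B$. Lemma~\ref{lem:step}(a) gives $\B^B_{t+1}\lessdot\B_{t+1}$. Let $\mathcal R^B_{t+1}$ consist of the $\rho^h$, for $\rho\in\mathcal R^B_t$ and $h$ from a family of guardrails as in Fact~\ref{fact:guard}. Then (d) follows from Lemma~\ref{lem:step}(b). Any $\rho^h$ can serve as the designated extension of $\rho$.

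For $\pi\in G$, let $\pi_Y$ be its component in $G(Y)$. We have $\pi\tau Q=\pi_Y\tau Q$: in type 0, $G(J\setminus Y)$ fixes the memory pointwise, and in the other types $Q$ depends only on the memory, which is $G$-invariant. So we can let $\pi$ move an explicit condition $q$ at the copy $\tau$ to $\pi q$ at the copy $\pi_Y\tau$. At a type 4 coordinate, $\pi$ sends $q$ to $\pi q$ and does not move the coordinate. This gives (b). Each explicit condition mentions only countably many elements of $\B_t$, so it lies in some $\B^B_{t+1}$.

\smallskip
\textbf{From $t$ to $t+1$, for odd $t$.} Take the ultrapowers by $\mathcal U$ of $\B_t$ and of all $\B^B_t$, and let $G$ act coordinatewise. Let $\mathcal R^B_{t+1}$ consist of the maps $[p_\beta]\mapsto[\rho_\beta(p_\beta)]$, for all sequences $(\rho_\beta)_{\beta<\kappa}$ from $\mathcal R^B_t$. There are at most $\mu^\kappa=\mu$ of them. The constant sequences give the designated extensions. For $[p_\beta]>0$, the threshold for $k$ in (d) is the same for $\mathcal U$-almost all $p_\beta$, so (d) is preserved.

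\smallskip
\textbf{Limit stages.} Take the completions of the direct limits. These are ccc, as for finite support iterations. For $t'<t$ and $\rho\in\mathcal R^B_{t'}$, let $\bar\rho$ be the union of the designated extensions of $\rho$. If $\bar\rho(p)>0$, then $\bar\rho(p)$ is a reduction of $p$ to the direct limit of the $\B^B_{t''}$. Hence $\B^B_t\lessdot\B_t$. Lemma~\ref{lem:sik}, applied to the pairs $(\bar\rho(p),p)$, extends $\bar\rho$ to a retraction on $\B_t$. We designate this extension, and let $\mathcal R^B_t$ consist of all retractions obtained in this way. Then (d) holds by density.
\end{proof}

We write $\B=\B_{\la a}$ and $\B^B=\B^B_{\la a}$. Note that $\B=\bigcup_{t<\la a}\B_t$.

\subsection{The LCU property}

\begin{lemma}\label{lem:rec}
Let $m\le2$, $j\in J_m$ and $p\in\B\setminus\{0\}$. For all large enough $k$, the family $(\pi_{j,k}^l\,p)_{l\in\omega}$ satisfies $(*_m)$.
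\end{lemma}

\begin{proof}
We prove this for $p\in\B_t$ by induction on $t$. It is enough to consider a dense set of $p$, so limit stages are clear. A condition of stage 0 is fixed by $\pi_{j,k}$ for large $k$. In an ultrapower, the threshold for $k$, and the numbers $n'$ in $(*_1)$, are constant on a set in $\mathcal U$.

Now let $(p,\bar q)$ be explicit, and put $\pi=\pi_{j,k}$. We compare the translates of $\bar q$. Consider a coordinate in its support, of type $\ell$ and with segment $Y$ (empty for $\ell=4$).
\begin{itemize}
\item If $j\in Y$, then the powers of $\pi$ move the coordinate to pairwise different copies. For large $k$, no other coordinate of the support is in the same $\pi$-orbit, since only finitely many generators occur in the indices $\tau$ of the support. So no two translates use a common coordinate of this kind.
\item If $j\in J^\ell\setminus Y$, then $\pi$ fixes both the coordinate and the condition on it.
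\item Otherwise $\ell>m$. Then $\pi$ fixes the coordinate and the trunk, and Fact~\ref{fact:trunk} applies.
\end{itemize}
Together with the induction hypothesis for $p$, this gives the claim for $m=0$ and $m=2$. For $m=1$, let $r$ be the size of the support. Among enough translates we find $2^rn$ whose first components have a nonzero meet. Strengthening this meet and halving the family at most $r$ times leaves $n$ translates with a common extension.
\end{proof}

\begin{lemma}\label{lem:lcu}
$\B$ forces $\LCU_\ell(\theta)$ in the following cases, with witnesses computed from the Cohen reals $c_\nu$, $\nu\in J\cup\Delta$:
\[
\begin{array}{ll}
\ell=0,\ \theta\in\{\la s,\la r\};\qquad&\ell=1,\ \theta\in\{\lambda_1,\lambda_8\};\\
\ell=2,\ \theta\in\{\lambda_2,\lambda_7\};&\ell=3,\ \theta\in\{\lambda_3,\lambda_6\}.
\end{array}
\]
\end{lemma}

\begin{proof}
Let $g$ be a name for a potential bound. For $\ell\le2$, choose a segment $Y$ such that $G(J\setminus Y)$ fixes $g$, and let $j\in J_\ell\setminus Y$. We show that $g$ does not bound the witness derived from $c_j$. In each case we take $k\ge k_0$ large enough for Lemma~\ref{lem:rec}, and put $\pi=\pi_{j,k}$.

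$\ell=0$: The witness is $c_j\bmod2$. Suppose that $p$ forces it to have constant value $\varepsilon$ on $g\setminus k_0$. Then $\pi p$ forces the opposite value on $g\setminus k$. This contradicts $(*_0)$.

$\ell=1$: The witness is $c_j$, and we use slaloms in $\mathbb Z$. Suppose that $p$ forces $c_j(n)\in g(n)$ for all $n\ge k_0$. By $(*_1)$, some $k+1$ translates of $p$ have a common extension. It forces $k+1$ different shifts of $c_j(k)$ into $g(k)$, which is impossible.

$\ell=2$: In the space $\prod_n\mathbb Z/2^n\mathbb Z$, the witness is the null set of all $x$ with $x(n)\equiv c_j(n)$ for infinitely many $n$. Suppose that $p$ forces $g(n)\not\equiv c_j(n)$ for all $n\ge k_0$. The translates $\pi^lp$ with $l<2^k$ together exclude every value of $g(k)$. This contradicts $(*_2)$.

$\ell=3$: The witnesses are $(|c_{(\xi,0)}|)_{\xi<\lambda_3}$ and $(|c_{(0,\eta)}|)_{\eta<\lambda_6}$. Choose a box $B$ such that $g$ is a $\B^B$-name, and let $\delta\notin B$. Suppose that $p$ forces $|c_\delta(n)|\le g(n)$ for all $n\ge k_0$. Take $k\ge k_0$ and $\rho$ as in \ref{con}(d), and choose $l$ with $\rho(p)\wedge\|g(k)=l\|>0$. We have
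\[p\wedge\|g(k)=l\|\le\bigvee_{|n|\le l}\|c_\delta(k)=n\|.\]
But $\rho$ maps the left side to a nonzero element, and the right side to $0$.
\end{proof}

The next lemma is the usual preservation argument for small forcings, with an additional case for ultrapowers.

\begin{lemma}\label{lem:luzin}
For each $\B$-name $K$ of a meager $F_\sigma$ set there is $X\in[\lambda]^{\le\mu}$ such that $\Vdash c_\alpha\notin K$ for all $\alpha\in\lambda\setminus X$.
\end{lemma}

\begin{proof}
We use induction on $t$, and can assume that $K$ is closed nowhere dense. By the ccc, it is enough to show that $K$ is forced to contain at most $\mu$ of the $c_\alpha$. This is clear for $t=0$.

In a product step, $K$ is a name for a countable subproduct, which has size at most $\mu$. In the $\B_t$-extension, each condition $q$ of this subproduct gives the closed nowhere dense set $K_q=\{x:q\Vdash x\in K\}$. If $c_\alpha$ ends up in $K$, then it is in some $K_q$. So the induction hypothesis applies.

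At a limit stage $t$, argue in the same way. For each $t'<t$, use the set of reals of the $\B_{t'}$-extension that the whole quotient forces into $K$. In an ultrapower we have $K=[K_\beta]$, and by Fact~\ref{fact:ult} the union of the sets $X$ for the $K_\beta$ works.
\end{proof}

\subsection{Dealing with $\fk u$}

The part of $\B$ generated by two boxes depends on the links between them. However, the compatibility of two elements, one from each box, does not.

\begin{lemma}\label{lem:comp}
For boxes $B$ and $B'$, the relation $\{(a,a')\in\B^B\times\B^{B'}:a\wedge a'>0\}$ belongs to $V_{B\cup B'}$.
\end{lemma}

\begin{proof}
By \ref{con}(c), the constructions for $B$, $B'$ and $B\cap B'$ are in $V_{B\cup B'}$. We show that the relation at stage $t$ can be computed from them by a recursion on $t$, which can then be carried out in $V_{B\cup B'}$. Since $\B^B_t$ and $\B^{B'}_t$ are complete subalgebras of $\B_t$, it suffices to compute the relation on dense subsets.

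At stage 0, compatibility is checked factor by factor. The only links that matter and are unknown to $V_{B\cup B'}$ join a real present only in $B$ with a real present only in $B'$. Conditions on two such reals are compatible whether they are linked or not.

In an ultrapower, $[a_\beta]$ and $[a'_\beta]$ are compatible iff $a_\beta$ and $a'_\beta$ are compatible for almost all $\beta$. At a limit, the earlier stages form dense subsets.

In a product step, say that explicit conditions $(p,\bar q)$ of $\B^B_{t+1}$ and $(p',\bar q')$ of $\B^{B'}_{t+1}$ \emph{match} if $p\wedge p'>0$ and, at each common coordinate, $\bar q$ and $\bar q'$ have the same trunk (in type 4) or are equal (in the other types). Matching conditions are compatible.

Conversely, suppose that two explicit conditions lie in one $\B_{t+1}$-generic filter. At a common coordinate of type 4, extend both trunks along the generic real to the same length. At any other common coordinate the memory is contained in $\B^{B\cap B'}_t$, so we can pass to one common explicit extension in the filter. Suitable first components exist by genericity for $\B^B_t$ and $\B^{B'}_t$. So two conditions are compatible iff they have matching extensions.
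\end{proof}

\begin{lemma}\label{lem:key}
Let $B,B'$ be boxes with $(\xi,0)\in B\setminus B'$ and $(0,\eta)\in B'\setminus B$. Let $z$ be a $\B^B$-name and $z'$ a $\B^{B'}$-name such that $z\cap z'$ is forced to be infinite. Then for all large enough $i<\la u$ with $\sigma(i)=*$,
\[\|z\text{ decides }g_{i,(\xi,0)}\|\wedge\|z'\text{ decides }g_{i,(0,\eta)}\|=0.\]
\end{lemma}

\begin{proof}
Set $Z=B\cup B'$. Then $\xi,\eta>0$ and $(\xi,\eta)\notin Z$. For $\varepsilon,\varepsilon'\in2$, let $X_{\varepsilon,\varepsilon'}$ be the set of $i$ with $\sigma^Z(i)=*$ such that
\[\|g_{i,(\xi,0)}\text{ is eventually }\varepsilon\text{ on }z\|\quad\text{and}\quad\|g_{i,(0,\eta)}\text{ is eventually }\varepsilon'\text{ on }z'\|\]
are compatible. The first value is computed in $\B^B$, and the second in $\B^{B'}$. So $X_{\varepsilon,\varepsilon'}\in V_Z$ by Lemma~\ref{lem:comp}.

It suffices to show that these four sets are bounded. Otherwise, Lemma~\ref{lem:oracle}(b) gives some $i\in X_{\varepsilon,\varepsilon'}$ with $\sigma(i)=(\xi,\eta,\varepsilon+\varepsilon'+1\bmod 2)$. The sum of the two reals is then forced to be eventually $\varepsilon+\varepsilon'+1$. But some condition forces it to be eventually $\varepsilon+\varepsilon'$ on the infinite set $z\cap z'$.
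\end{proof}

\section{Sixteen different values}

\begin{theorem}\label{thm:main}
Assume GCH. Let $\kappa$ be measurable, and let
\begin{multline*}
\aleph_1<\la p<\kappa<\la h<\la s<\lambda_1<\lambda_2<\lambda_3<\lambda_4<\la a<\\
<\lambda_5<\lambda_6<\lambda_7<\lambda_8<\la r<\la u<\lambda_9
\end{multline*}
be regular. Then some cofinality preserving forcing extension satisfies
\begin{gather*}
\fk p=\la p,\quad\fk h=\la h,\quad\fk s=\la s,\quad\addN=\lambda_1,\quad\covN=\lambda_2,\\
\fk b=\lambda_3,\quad\nonM=\lambda_4,\quad\fk a=\la a,\quad\covM=\lambda_5,\quad\fk d=\lambda_6,\\
\nonN=\lambda_7,\quad\cofN=\lambda_8,\quad\fk r=\la r,\quad\fk u=\la u,\quad2^{\aleph_0}=\lambda_9,
\end{gather*}
as well as $\fk i\ge\la u$. If $\kappa$ is omitted from the hypothesis, the same holds with the clause about $\fk a$ omitted.
\end{theorem}

Adding $\mu^{++}$ Cohen subsets of $\mu=\lambda_9^+$ gives a model $V$ of Assumption~\ref{asm}. We add $\sigma$ and construct $\B$ as in Section~\ref{sec:init}. Following \cite{GKMS22}, we now restrict $\B$ to an intersection of elementary submodels.

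In $V[\sigma]$, choose three increasing chains of elementary submodels of a large $H(\theta')$ with a fixed well-order:
\[
\begin{array}{ll}
(M^0_\alpha)_{\alpha<\lambda_4},&\text{with models of size }\mu^+;\\
(M^1_\beta)_{\beta<\lambda_5},&\text{with models of size }\mu;\\
(M^2_\gamma)_{\gamma<\la h},&\text{with models of size }\lambda_9.
\end{array}
\]
Each model is closed under ${<}\la h$-sequences and includes its own cardinality as a subset. It contains as elements the whole construction of Section~\ref{sec:init}, the chains listed before its own, and each earlier model of its own chain. Let $M^*$ be the intersection of the three unions, and set
\[\B^*=\B\cap M^*.\]

The well-order provides definable Skolem functions, so $M^*$ is an elementary submodel. It is closed under ${<}\la h$-sequences, has size $\lambda_9$, and includes $\lambda_9$. Hence $\B^*\lessdot\B$, and the $\B^*$-names for reals are exactly the $\B$-names that lie in $M^*$. Borel statements about them have the same Boolean value in both algebras. All stages, boxes, segments and members of $J$ and $\Or$ belong to $M^*$.

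Set $\delta_\alpha=M^0_\alpha\cap\lambda$ and $\zeta_\beta=M^1_\beta\cap\mu^+$. These are ordinals, and they belong to $M^*$. Indeed, each lies in the next model of its own chain and in the models of the later chains, and $\mu^+\subseteq M^0_0$. So $(\delta_\alpha)_{\alpha<\lambda_4}$ is increasing and cofinal in $M^*\cap\lambda$, and $(\zeta_\beta)_{\beta<\lambda_5}$ is increasing and cofinal in $M^*\cap\mu^+$.

\begin{lemma}\label{lem:absorb}
There are $N_{t,\alpha,\beta}\in\mathcal N_t\cap M^*$, for even $t<\la a$, $\alpha<\lambda_4$ and $\beta<\lambda_5$, with the following property. Let $x$ be a $\B^*$-name for a real, and let $\ell\le3$. If $t,\alpha,\beta$, the box $B$ and the segment $Y$ of $J^\ell$ are large enough, then $x$ is a $\C^\ell(t,N_{t,\alpha,\beta},B,Y)$-name, and in particular a $\C_{N_{t,\alpha,\beta}}$-name.
\end{lemma}

\begin{proof}
Let $e$ be the least bijection from $\mu^+$ to $\delta_\alpha$. Then $e\in M^*\cap M^1_0$, so
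\[\lambda\cap M^0_\alpha\cap M^1_\beta=e[\zeta_\beta]\in M^*.\]
Applying the least enumeration of $\B_t$, we see that $\B_t\cap M^0_\alpha\cap M^1_\beta$ is an element of $M^*$. It has size at most $\mu$. By elementarity, it is contained in $\C_N$ for some $N\in\mathcal N_t\cap M^*$, which we take as $N_{t,\alpha,\beta}$. A name consists of countably many elements, so the claim follows from \ref{con}(a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathbb T$ be the forcing $2^{<\la p}$ of $V[\sigma]$, and let $G^*\times H$ be generic for $\B^*\times\mathbb T$. Put $W=V[\sigma][G^*]$. The final model is $W[H]$.

$\mathbb T$ has size $\la p$, and by Easton's lemma it adds no ${<}\la p$-sequences to $W$. So cofinalities are preserved, and $W$ and $W[H]$ have the same reals. We can also regard $W[H]$ as a ccc extension of $V[\sigma][H]$ by $\B^*$, with the same names for reals. There are $\lambda_9$ such names, among them $c_\alpha$ for $\alpha<\lambda_9$. Hence $2^{\aleph_0}=\lambda_9$.

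\smallskip
\textbf{Step 1: Cicho\'n's diagram, $\fk s$ and $\fk r$.}
For each $\ell\le4$, consider the generics of type $\ell$ with $N=N_{t,\alpha,\beta}$. For $\ell\le3$ we take the principal ones, and for $\ell=0$ those of (F1). Their names are in $M^*$. By Lemma~\ref{lem:absorb}, they witness $\COB_\ell$ for the following cardinals.
\[
\begin{array}{ll}
\ell=4:&\lambda_4,\ \la a,\ \lambda_5;\\
\ell=3:&\text{those for }\ell=4,\text{ and }\lambda_3,\ \lambda_6;\\
\ell=2:&\text{those for }\ell=3,\text{ and }\lambda_2,\ \lambda_7;\\
\ell=1:&\text{those for }\ell=2,\text{ and }\lambda_1,\ \lambda_8;\\
\ell=0:&\text{those for }\ell=1,\text{ and }\la s,\ \la r.
\end{array}
\]
In each line, $\LCU_\ell$ holds for the smallest and for the largest cardinal. For $\ell\le3$ this is Lemma~\ref{lem:lcu}, whose witnesses are $\B^*$-names.

For $\ell=4$, note that the set of reals eventually different from a given one is meager and $F_\sigma$. If its name is in $M^*$, then we can take the set $X$ of Lemma~\ref{lem:luzin} in $M^*$. Then $\sup X\in M^*\cap\lambda$ and $\sup(X\cap\mu^+)\in M^*\cap\mu^+$. So $(c_{\delta_\alpha})_{\alpha<\lambda_4}$ and $(c_{\zeta_\beta})_{\beta<\lambda_5}$ are witnesses.

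By the remark after Definition~\ref{def:lcu}, all ten numbers $\fk b_\ell$ and $\fk d_\ell$ have the required values.

\smallskip
\textbf{Step 2: $\fk u\le\la u$.}
There are $\la u$ selected generics whose model is some $N_{t,\alpha,\beta}$. Their names are in $M^*$ and form a centered set. We show that they generate an ultrafilter, together with the cofinite sets.

Let $z$ be a $\B^*$-name for a subset of $\omega$. It is a $\B_{t_0}$-name for some even $t_0$. Let $z'\in M^*$ name whichever of $z$ and $\omega\setminus z$ is in $U_{t_0}$. By Lemma~\ref{lem:absorb}, $z'$ is a $\C^0(t,N_{t,\alpha,\beta},B,Y)$-name for suitable parameters with $t\ge t_0$. The statement ``$\Vdash_{\B_t}z'\in U_t$'' holds in $V[\sigma]$, so some $s\subseteq\sigma$ forces it over $V_B$. Then $z'\in F_s$, and the corresponding selected generic is almost contained in $z'$.

\smallskip
\textbf{Step 3: $\fk u\ge\la u$ and $\fk i\ge\la u$.}
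In $V[\sigma][H]$, suppose that $p\in\B^*$ forces $\{z_h:h\in I\}$ to be a base of a nonprincipal ultrafilter, where $|I|<\la u$. Redefine each $z_h$ to be $\omega$ outside $p$. Then all $z_h\cap z_{h'}$ are forced to be infinite. Fix boxes $B_h$ such that $z_h$ is a $\B^{B_h}$-name.

There are fewer than $\la u$ instances of Lemma~\ref{lem:key} involving two of these names. By Lemma~\ref{lem:oracle}(a), we can fix one $i$ with $\sigma(i)=*$ that is large enough for all of them.

Now work in a generic extension with $p$ in the generic filter, and make the following choices.
\begin{enumerate}
\item For each $\eta<\lambda_6$, choose $h_\eta$ such that $z_{h_\eta}$ decides $g_{i,(0,\eta)}$.
\item As $\lambda_3<\lambda_6$ and $\lambda_6$ is regular, there are $\xi<\lambda_3$ and an unbounded $E\subseteq\lambda_6$ with $(\xi,0)\notin B_{h_\eta}$ for all $\eta\in E$.
\item Choose $h$ such that $z_h$ decides $g_{i,(\xi,0)}$, and a box $B\supseteq B_h$ containing $(\xi,0)$.
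\item Choose $\eta\in E$ with $(0,\eta)\notin B$. Let $B'$ be the least box that includes $B_{h_\eta}$ and contains $(0,\eta)$. Then $(\xi,0)\notin B'$.
\end{enumerate}
Lemma~\ref{lem:key} applies to $z_h$, $z_{h_\eta}$, $B$, $B'$, $\xi$ and $\eta$. So (1) and (3) contradict the choice of $i$.

For $\fk i$, start with a maximal independent family of size less than $\la u$. Let $I$ be the set of finite partial functions from its index set to $2$, and let $z_h$ be the corresponding Boolean combination. Then $z_h\cap z_{h'}$ is infinite for compatible $h,h'$.

As in \cite{GS}, there is $h^*\in I$ such that every real is decided by $z_h$ for densely many $h\supseteq h^*$. Otherwise, take a maximal antichain of $h\in I$ for which some real $f_h$ is not decided by any $z_{h'}$ with $h'\supseteq h$. These $z_h$ are pairwise disjoint. A real that agrees with $f_h$ on each $z_h$ is then decided by no Boolean combination, contradicting maximality.

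Now repeat the argument above, with three changes. In (1), take $h_\eta\supseteq h^*$. In (2), thin out $E$ so that the $h_\eta$ form a $\Delta$-system and agree on its root, and in (3) let $h$ extend this common part. In (4), choose $\eta$ such that $h_\eta$ is also compatible with $h$; this excludes only finitely many $\eta\in E$.

\smallskip
\textbf{Step 4: $\fk a=\la a$.}
The generics $a_t$ from (F4) have names in $M^*$ and form an almost disjoint family. Let $z$ be an infinite set from the $\B_t$-extension, $t$ even. If $z$ is almost disjoint from all $a_{t'}$ with $t'<t$, then $z\cap a_t$ is infinite by genericity. So the family is maximal, and $\fk a\le\la a$.

Conversely, we know that $\fk a\ge\fk b>\kappa$. In $V[\sigma][H]$, suppose that $p$ forces $(z_\alpha)_{\alpha<\nu}$ to be infinite and pairwise almost disjoint, where $\kappa\le\nu<\la a$. There is an odd $t$ such that $p\in\B_t$ and all $z_\alpha$ are $\B_t$-names. Since $|\mathbb T|<\kappa$, there is a subsequence $(z_{\alpha(\beta)})_{\beta<\kappa}$ that belongs to $V[\sigma]$. By closure, it belongs to $M^*$. So the $\B_{t+1}$-name $z=[z_{\alpha(\beta)}]$ is a $\B^*$-name. By Fact~\ref{fact:ult}(b), $p$ forces that $z$ is infinite and almost disjoint from every $z_\alpha$.

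\smallskip
\textbf{Step 5: $\fk h=\la h$ and $\fk p=\la p$.}
First, $W\models\fk p\ge\la h$. A centered set of fewer than $\la h$ many $\B^*$-names is an element of $M^*$. By Lemma~\ref{lem:absorb}, it appears in (F2) for parameters from $M^*$, and the principal generic is a pseudo-intersection.

Next we show $\fk h\le\la h$, using an argument from \cite{Bl89}. Let $W_\gamma$ be the extension of $V[\sigma]$ by the complete subalgebra $\B^*\cap M^2_\gamma$. Every real lies in some $W_\gamma$. No $W_\gamma$ contains all reals: it has only $\lambda_9$ names for reals, so by the ccc there is $\alpha<\mu$ such that $c_\alpha$ is forced to differ from all of them. By elementarity we find such an $\alpha$ in $M^2_{\gamma+1}\cap\mu\subseteq M^*$.

Let $D_\gamma$ be the open family of infinite sets that have no infinite subset in $W_\gamma$. To see that it is dense, let $x\in W_{\gamma'}$ be infinite, with $\gamma'\ge\gamma$. Identify $x$ with $2^{<\omega}$ in $W_{\gamma'}$, and take the set of initial segments of a real outside $W_{\gamma'}$. This is a subset of $x$ in $D_\gamma$. The $D_\gamma$ have empty intersection, so $\fk h\le\la h$ in $W[H]$.

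Now let $\dot D\in W$ be a $\mathbb T$-name for a dense open family. Then $\{x:\ \Vdash_{\mathbb T}x\in\dot D\}$ is dense open in $W$. Indeed, as $|\mathbb T|<\fk p$ in $W$, we can shrink a given set once for each condition of $\mathbb T$, so that some extension of that condition forces the set into $\dot D$. Therefore $\fk h\ge\la h$ remains true in $W[H]$.

We have $\fk p\ge\la p$ in $W[H]$, since no shorter sequences are added. In $W$, use $\fk p>\la p$ to assign infinite sets to the nodes of $\mathbb T$, almost decreasing along branches and almost disjoint for incompatible nodes. Then $H$ gives a tower of length $\la p$. A pseudo-intersection of it would lie in $W$ and would define $H$. So $\fk p=\la p$.

\smallskip
\textbf{Without the measurable cardinal,} set $\B_{t+1}=\B_t$ and $\B^B_{t+1}=\B^B_t$ for odd $t$. The ultrapowers were needed only for the lower bound in Step 4, so all other conclusions remain valid.
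\end{proof}

\begin{remark}\label{rem:end}
In the version without a measurable cardinal, all values can be taken below $\aleph_\omega$.

Our model does not separate all the characteristics of \cite{Bl10}. The chain $(W_\gamma)_{\gamma<\la h}$ also gives $\fk g=\fk h$, by \cite{Bl89}. For $\fk i$ we only know $\fk u\le\fk i\le2^{\aleph_0}$, and we have not tried to include $\fk m$ and $\fk e$. Whether these four can be added as further distinct values is left open.
\end{remark}

\end{document}
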